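\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb R}
\def\H{\mathbb H}
\def\Z{\mathbb Z}
\def\pr{\operatorname{pr}}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}

\title[A bilinear bound for the intersection pairing]{A bilinear bound for the intersection pairing on hyperbolic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

This note gives a short proof of M.~Kapovich's bound for intersection numbers of surfaces in hyperbolic 4-manifolds. The proof does not use incompressibility, and the resulting bound is linear in each of the two Euler characteristics.

\section{Introduction}

1.1. Consider first two closed curves on a hyperbolic surface of injectivity radius at least $\varepsilon$. Their intersection number is at most $C(\varepsilon)$ times the product of their lengths, because two short geodesic arcs cross at most once. The constant has to blow up when a nonseparating geodesic is pinched; see \cite{MM}. In dimension 4 curves are replaced by surfaces, and length by area, which is controlled by topology. We shall see that here the constant does not blow up.

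\medskip
1.2. Throughout, $M$ is a complete oriented hyperbolic 4-manifold and $\langle\cdot,\cdot\rangle$ is its intersection pairing. The \emph{simplicial norm} $\|\xi\|$ of a real homology class is the infimum of $\sum|w_i|$ over the singular cycles $\sum w_i\Delta_i$ representing $\xi$.

\begin{thm}\label{main}
There is an absolute constant $C$ such that for every $M$ and all $\xi_1,\xi_2\in H_2(M,\R)$,
$$
|\langle\xi_1,\xi_2\rangle|\le C\,\|\xi_1\|\,\|\xi_2\| .
$$
\end{thm}

The fundamental class of a closed connected oriented surface $\Sigma$ has norm at most $2|\chi(\Sigma)|$, and continuous maps do not increase the norm \cite{G}. Hence:

\begin{cor}\label{surf}
For arbitrary maps $\sigma_j:\Sigma_j\to M$ $(j=1,2)$ of closed connected oriented surfaces,
$$
|\langle[\sigma_1],[\sigma_2]\rangle|\le 4C\,|\chi(\Sigma_1)|\,|\chi(\Sigma_2)| .
$$
\end{cor}

This contains the main theorem of Kapovich \cite[Theorem 1.2]{Ka}, which bounds the left side by a function of the two Euler characteristics when both maps are \emph{incompressible}, that is, injective on $\pi_1$. It also confirms his conjecture \cite[\S1.7]{Ka} that this hypothesis is unnecessary.

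\medskip
1.3. Applying Corollary \ref{surf} to the zero section of a plane bundle gives:

\begin{cor}
If the total space of an oriented $\R^2$-bundle over a closed oriented surface of genus $g\ge2$ has a complete hyperbolic metric, then its Euler number satisfies $|e|\le 4C(2g-2)^2$.
\end{cor}

The explicit bounds in \cite{Ka} grow at least exponentially with $g$. Gromov, Lawson and Thurston \cite{GLT} conjectured that $|e|\le 2g-2$; our method does not give this.

\medskip
1.4. Two other results are related. Reznikov \cite{R} bounded intersection numbers of singular surfaces in a closed negatively curved 4-manifold in terms of their genera, the pinching, and the Euler characteristic of the manifold (we follow the account in \cite{Be}). Belegradek \cite{Be} proved finiteness theorems for the intersection pairings of hyperbolic manifolds whose holonomies form a precompact family of representations of a fixed group.

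\medskip
1.5. In \cite[Theorem 1.3]{Ka} a similar bound is stated, without a separate proof, for the \emph{geometric} intersection number. For maps in general position that statement is false, as we show in the Appendix. So the algebraic count in Corollary \ref{surf} cannot be replaced by the geometric one.

\medskip
1.6. The proof goes as follows. Represent both classes by cycles made of geodesic triangles, and smooth the first cycle to a closed 2-form $\omega$. We must integrate $\omega$ over the second cycle. On the thick part of $M$ the form is bounded. On a Margulis tube $\omega=d\alpha$, so we only need the integral of $\alpha$ over a 1-cycle $c$ in the boundary of the tube. Up to a finite cover, an abelian Lie group acts on the tube. Moving $c$ along a \emph{shortest} path in this group changes the integral by a bounded amount, because such a path spends little time in any unit ball. We may therefore move $c$ far away or average $\alpha$ over the group, and an invariant form is estimated by integration in one variable.

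Two ideas are taken from \cite{Ka}: the reduction to Margulis tubes, and the use of the monotonicity of the boundary of a tube (\S\S2.6 and 2.11 there, Lemma \ref{profile} here). No result of that paper is used. Its pleated surfaces, long and short triangles, index estimates, ruled films and maximality condition are not needed. Straightening is due to Gromov and Thurston, and averaging of forms to E.~Cartan. Pointwise bounds for dual forms are played against the simplicial norm in \cite{BSV,BD}, with constants depending on the injectivity radius.

\medskip
1.7. Section 2 contains the estimate for one tube, and Section 3 deduces Theorem \ref{main}. The Appendix is independent of both.

\section{Closed forms on Margulis tubes}

2.1. {\bf Notations.} We write $X\lesssim Y$ if $X$ is at most an absolute constant times $Y$. The open ball of radius $R$ about $x$ is $B(x,R)$. Chains are finite and have real coefficients. They serve only as domains of integration, so we regard them as currents, and $|c|$ denotes the mass (weighted length or area) of $c$. Chains will only be cut along sets defined locally by finitely many real-analytic inequalities, so the pieces are piecewise smooth.

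For a discrete torsion-free group $H$ of isometries of $\H^4$ put
$$
\ell_H(x)=\min\{d(x,hx): h\in H,\ h\ne1\}.
$$
This function is 2-Lipschitz. On $\H^4/H$ it is twice the injectivity radius.

\begin{dfn}
A nontrivial discrete torsion-free group $H$ of orientation-preserving isometries of $\H^4$ is \emph{standard} if it is cyclic or consists of Euclidean translations of the upper half-space $\{x_4>0\}$.
\end{dfn}

In this section $H$ is standard, $N=\H^4/H$ and $0<s\le1$. We consider the following subsets of $N$:
$$
T=\{\ell_H\le s\},\qquad S=\{\ell_H=s\},\qquad U=\{\ell_H<2s\}.
$$
We call $T$ a Margulis tube also when it is a cusp.

\begin{thm}\label{tube}
Let $\omega$ be a smooth closed 2-form on $U$ whose support meets $T$ in a compact set. Let $m$ be a finite positive measure on $N$ such that
\begin{equation}\label{dom}
|\omega(x)|\le m(B(x,1))\qquad\text{for all }x\in S .
\end{equation}
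Then for every 2-chain $Z$ in $T$ whose boundary $c=\partial Z$ lies in $S$,
$$
\Big|\int_Z\omega\Big|\lesssim m(N)\,|c| .
$$
\end{thm}

The proof occupies the rest of the section. Note first that $\omega$ has no periods. If $H$ is loxodromic, then $U$ deformation retracts to a closed geodesic. If $H$ is parabolic and fixes $\infty$, then any cycle in $U$ can be pushed vertically into $T$ and off the support of $\omega$. So $\omega=d\alpha$ on $U$, and we have to estimate $\int_Z\omega=\int_c\alpha$.

\medskip
2.2. The hypothesis (\ref{dom}) enters only through the following lemma.

\begin{lem}\label{path}
If a path $\gamma$ in $S$ has length at most $K$ inside each unit ball of $N$, then the arclength integral $\int_\gamma|\omega|$ is at most $K\,m(N)$.
\end{lem}

\begin{proof}
By (\ref{dom}) and Fubini's theorem, $\int_\gamma|\omega|\le\int_N \operatorname{length}(\gamma\cap B(y,1))\,dm(y)$.
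\end{proof}

Let $A$ be a connected abelian Lie group, equipped with an invariant flat metric, which acts on $N$ by isometries. It necessarily preserves $T$, $S$ and $U$.

\begin{lem}\label{sweep}
Let $c'$ be a 1-cycle in $S$ and let $K>0$. Suppose that for each point $x$ of $c'$ there is $\lambda>0$ such that

(i) the map $A\to N$, $g\mapsto gx$, is $K\lambda$-Lipschitz;

(ii) $d(x,gx)\le2$ implies $d_A(1,g)\le K/\lambda$.

\noindent Then for every $g\in A$,
$$
\Big|\int_{gc'}\alpha-\int_{c'}\alpha\Big|\le K^2\,m(N)\,|c'| .
$$
\end{lem}

\begin{proof}
Let $v\mapsto g_v$ be a shortest unit speed geodesic from $1$ to $g$, and let $x$ be a point of $c'$. If $g_vx$ and $g_{v'}x$ lie in one unit ball, then $|v-v'|=d_A(g_v,g_{v'})\le K/\lambda$ by (ii). By (i) the path $v\mapsto g_vx$ therefore has length at most $K^2$ in this ball. By Lemma \ref{path}, the integral of $|\omega|$ along the path is at most $K^2m(N)$.

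These paths sweep out a 2-chain in $S$ with boundary $gc'-c'$. Since each $g_v$ is an isometry, the integral of $\omega$ over this chain is at most $K^2m(N)|c'|$ in absolute value. Now apply Stokes' theorem.
\end{proof}

2.3. {\bf Proof of Theorem \ref{tube} for groups of translations.} After rescaling, $S=\{x_4=1\}/H$. Let $A=\R^3/H$, with the Euclidean metric. Translation by a vector $v$ moves the points of $\{x_4=1\}$ by the distance $d$ given by $2\sinh(d/2)=|v|$. So Lemma \ref{sweep} applies to $c$ with $\lambda=1$ and $K=2\sinh1$. It remains to find $g\in A$ with $\int_{gc}\alpha=0$.

If $A$ is noncompact, choose $g$ such that $gZ$ misses the support of $\omega$. If $A$ is compact, the mean of $\int_{gc}\alpha$ over $A$ equals $\int_c\bar\alpha$, where $\bar\alpha$ is the mean of the forms $g^*\alpha$. The restriction of $\bar\alpha$ to the torus $S$ is translation invariant, hence closed. The cycle $c$ bounds in $S$, namely it bounds the vertical projection of $Z$. Thus the mean is zero, and the required $g$ exists. \qed

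\medskip
2.4. Now let $H$ be cyclic. In the upper half-space its generator is conjugate to a screw motion, or to a dilation composed with a rotation; the rotation may be trivial. It preserves the hyperbolic plane $\Pi$ which lies vertically over the axis of rotation in $\R^3$. Let $r$ be the distance to $\Pi$ and $\theta$ the angle around $\Pi$. In suitable coordinates $(t,u)$ on $\Pi$ the metric of $\H^4$ is
\begin{equation}\label{metric}
dr^2+\cosh^2 r\,dt^2+a^2du^2+b^2d\theta^2,\qquad a=f(t)\cosh r,\quad b=\sinh r ,
\end{equation}
and the generator shifts $(u,\theta)$ by some $(u_0,\theta_0)$ with $u_0>0$. Here $f(t)=e^t$ in the parabolic case and $f(t)=\cosh t$ in the loxodromic case.

Put $\kappa(u)=|u|/2$ in the first case and $\kappa(u)=\sinh(|u|/2)$ in the second. The shift by $(u,\theta)$ moves a point by the distance $d$ given by
\begin{equation}\label{disp}
\sinh^2(d/2)=a^2\kappa(u)^2+b^2\sin^2(\theta/2).
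\end{equation}
Indeed, the projection of the point to $\Pi$ moves by the distance $d'$ with $\sinh(d'/2)=f(t)\kappa(u)$, and $\cosh d=\cosh^2r\cosh d'-\sinh^2r\cos\theta$.

The shifts modulo $H$ form a 2-torus $A$ acting on $N$. Its orbits are the fibers of the map $\pr=(t,r)$ onto the half-plane $Q=\{u=\theta=0\}$, which we regard as embedded in $N$. We may assume that $S\neq\emptyset$. Call $\Lambda=\pr(S)=S\cap Q$ the \emph{profile} of the tube.

\begin{lem}\label{profile}
(i) The profile is the graph of a continuous function $r=\rho(t)$ over an interval $\{t:f(t)\le {\rm const}\}$, and $\rho=0$ at each finite endpoint.

(ii) If one moves along $\Lambda$ so that $f(t)$ increases, then $r$ and $b$ do not increase and $a$ does not decrease.

(iii) The length of $\Lambda$ inside any unit ball of $N$ is $\lesssim1$.

(iv) Any two points of an $A$-orbit in $S$ are joined in this orbit by a path of length at most $5\cosh r$.
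\end{lem}

\begin{proof}
By (\ref{disp}), $\ell_H$ is a function of $(a,b)$. It is nondecreasing in $b$, and it is strictly increasing in $a$ because the minimum defining it is attained. Consequently $\ell_H$ is strictly increasing in each of $f(t)$ and $r$, and it tends to infinity with each of them. So the equation $\ell_H(t,r)=s$ has exactly one solution $r$ if $\ell_H(t,0)\le s$, and none otherwise. This gives (i). Since $\ell_H$ is constant on $\Lambda$, the same monotonicity gives (ii), first for $r$ and $b$ and then for $a$.

For (iii), let $x\in N$ and $\lambda=\cosh r(x)$. On $B(x,1)$ we have $|r-r(x)|\le1$, hence $\lambda/e\le\cosh r\le e\lambda$, hence $|t-t(x)|\le e/\lambda$. The profile consists of at most two arcs on which both $t$ and $r$ are monotone. Inside the ball each of them has length at most $\int(|dr|+e\lambda|dt|)\le2+2e^2$.

For (iv), note that on $S$ we have $au_0/2\le\sinh(s/2)<1$ by (\ref{disp}). Every element of $A$ is a shift with $|u|\le u_0/2$ and $|\theta|\le\pi$. This gives a path of length at most $1+\pi b\le5\cosh r$.
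\end{proof}

2.5. {\bf Proof of Theorem \ref{tube} for cyclic groups.} Let $\bar\alpha$ be the mean of the forms $g^*\alpha$, $g\in A$. We first show that
\begin{equation}\label{avg}
\Big|\int_c\alpha-\int_c\bar\alpha\Big|\lesssim m(N)\,|c| .
\end{equation}

The shape of the orbits varies with $t$, so we cut $c$ at the levels $t_k=t_0+k$, $k\in\Z$. Sum $\cosh r$ over the points where $c$ crosses these levels, weighted by the absolute values of the coefficients of $c$. The mean of this sum over $t_0\in[0,1]$ is $\int_c\cosh r\,|dt|\le|c|$. Fix a generic $t_0$ for which the sum is at most $|c|$.

The 0-chain $\partial(c\cap\{t\le t_k\})$ has total weight zero, and it lies in a single orbit by Lemma \ref{profile}(i). By Lemma \ref{profile}(iv) it bounds a 1-chain $y_k$ in this orbit, with $\sum|y_k|\le5|c|$. Thus $c$ is the finite sum of the cycles
$$
c_k=c\cap\{t_k\le t\le t_{k+1}\}+y_k-y_{k+1},\qquad\text{and}\qquad \sum|c_k|\le11\,|c| .
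$$

We apply Lemma \ref{sweep} to $c_k$, using the metric $f(t_k)^2du^2+d\theta^2$ on $A$ and $\lambda=\cosh r(x)$. Since $|f'|\le f$, at a point $x$ of $c_k$ we have
$$
a/e\le\lambda f(t_k)\le ea,\qquad b\le\lambda\le1+b .
$$
So the orbit map is $e\lambda$-Lipschitz. If $d(x,gx)\le2$, then by (\ref{disp}) the element $g$ is represented by a shift with $|\theta|\le\pi$, $a|u|\lesssim1$ and $b|\theta|\lesssim1$. Hence $\lambda f(t_k)|u|\lesssim1$ and $\lambda|\theta|\lesssim1$. Both hypotheses of Lemma \ref{sweep} therefore hold with an absolute constant $K$. Summing its conclusion over $k$ and averaging over $g$ gives (\ref{avg}).

\medskip
2.6. It remains to estimate $\int_c\bar\alpha$. The form $\bar\omega=d\bar\alpha$ is the mean of the forms $g^*\omega$. Lemmas \ref{path} and \ref{profile}(iii), applied to the curves $g\Lambda$, give
$$
I:=\int_\Lambda|\bar\omega|\lesssim m(N).
$$
The functions $p=\bar\alpha(\partial_u)$ and $q=\bar\alpha(\partial_\theta)$ are smooth and $A$-invariant, and $q=0$ where $r=0$. Cartan's formula gives $dp=-\iota_{\partial_u}\bar\omega$ and $dq=-\iota_{\partial_\theta}\bar\omega$, so
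\begin{equation}\label{pq}
|dp|\le a\,|\bar\omega|,\qquad |dq|\le b\,|\bar\omega| .
\end{equation}
By invariance, $\bar\alpha=p\,du+q\,d\theta+\pr^*\beta$, where $\beta=\bar\alpha|_Q$. (Along arcs contained in $\{r=0\}$ the middle term is omitted.) The last term integrates to zero over $c$, because $\pr(c)$ is a cycle in the arc $\Lambda$. So does the closed form $du$, because $c=\partial Z$. Hence for any $x_0\in\Lambda$,
\begin{equation}\label{inv}
\int_c\bar\alpha=\int_c\big(p-p(x_0)\big)\,du+q\,d\theta .
\end{equation}

Choose $x_0$ with $t(x_0)=0$ in the loxodromic case and $t(x_0)=\min_ct$ in the parabolic case. Given $x\in\pr(c)$, we can travel along $\Lambda$, with $f(t)$ increasing, from $x_0$ to $x$ and then on to an endpoint of $\Lambda$, where $q=0$. By Lemma \ref{profile}(ii) we have $a\le a(x)$ on the first part of this path and $b\le b(x)$ on the second. Thus (\ref{pq}) gives
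$$
|p(x)-p(x_0)|\le a(x)\,I,\qquad |q(x)|\le b(x)\,I .
$$
By (\ref{metric}), $|du|=1/a$ and $|d\theta|=1/b$. So the 1-form on the right of (\ref{inv}) has norm at most $2I$ along $c$, and $|\int_c\bar\alpha|\lesssim m(N)|c|$. Together with (\ref{avg}), this proves Theorem \ref{tube}. \qed

\section{Proof of Theorem \ref{main}}

3.1. {\bf Notations.} Write $M=\H^4/G$, and view $\ell=\ell_G$ as a function on $M$. We use three classical facts.

(a) \emph{The Margulis lemma} \cite[Chapter D]{BP}. There is an absolute constant $0<\mu\le1$ such that each component $V$ of $\{\ell<\mu\}$ has the form $\{\ell_P<\mu\}/P$, with $\ell=\ell_P$ on $V$. Here $P\subset G$ is either a cyclic loxodromic group, or is conjugate to a group of Euclidean isometries of the upper half-space.

(b) \emph{Flat 3-manifolds} \cite[\S3.5]{W}. If a discrete torsion-free group of orientation-preserving isometries of $\R^3$ is not cyclic, then its translations form a subgroup of index at most $6$. So every group $P$ in (a) has a standard normal subgroup of index at most 6.

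(c) \emph{Thom forms} \cite{MQ}. An oriented Euclidean vector bundle with a metric connection has, for each $\varepsilon>0$, a Thom form which is supported in the vectors of length less than $\varepsilon$ and is invariant under all automorphisms preserving these structures.

Fix $\varepsilon=\mu/50$.

\medskip
3.2. Step 1. Take singular cycles representing $\xi_1$ and $\xi_2$, and let $n_1,n_2$ be the sums of the absolute values of their coefficients. Replace each simplex by the geodesic triangle having the same vertices in the universal cover. This gives cycles $z_1,z_2$ in the same classes. A geodesic triangle has area at most $\pi$, so $|z_j|\le\pi n_j$. It therefore suffices to prove that
\begin{equation}\label{goal}
|\langle\xi_1,\xi_2\rangle|\lesssim|z_1|\,|z_2| .
\end{equation}
Let $m$ be the weighted area measure of $z_1$, so that $m(M)=|z_1|$.

\medskip
3.3. Step 2. Apply (c) to $T\H^4$, identified with $\H^4\times\H^4$ by $(x,v)\mapsto(x,\exp_xv)$. We get a closed 4-form $\Phi$ supported in $\{d(x,y)<\varepsilon\}$. It is invariant under the diagonal action of the orientation-preserving isometries, hence bounded.

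The form $\Phi$ descends to a Thom form of $TM$. The covering $TM\to M\times M$ maps the zero section onto the diagonal, so the push-forward of this Thom form is Poincar\'e dual to the diagonal. The push-forward is given by the locally finite sum $\sum_{g\in G}(1\times g)^*\Phi$. Integrating it over $z_1$ in the second variable, we obtain a smooth closed compactly supported 2-form $\omega$ on $M$ with
$$
\int_{z_2}\omega=\pm\langle\xi_1,\xi_2\rangle,\qquad \omega(x)=\int_{y\in\tilde z_1}\Phi(\tilde x,y).
$$
Here $\tilde x$ is a lift of $x$, and $\tilde z_1$ is the full preimage of $z_1$ in $\H^4$. If $\ell(x)>2\varepsilon$, then $B(\tilde x,\varepsilon)$ embeds in $M$. Thus, for an absolute constant $C_0$,
\begin{equation}\label{thick}
|\omega(x)|\le C_0\,m(B(x,\varepsilon))\qquad\text{whenever }\ \ell(x)\ge\mu/24 .
\end{equation}

3.4. Step 3. Let $V$ and $P$ be as in (a), and let $H\subset P$ be the subgroup given by (b). Since $H$ is normal of index at most 6, the function $\ell_H$ descends to $V$ and satisfies $\ell\le\ell_H\le6\ell$ there. It is locally 2-Lipschitz. By the coarea inequality there is a generic $s\in[\mu/4,\mu/2]$ for which the chain
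$$
Z_V=z_2\cap\{x\in V:\ell_H(x)\le s\}
$$
satisfies $|\partial Z_V|\le(8/\mu)\,|z_2\cap V|$. Its boundary lies in $\{\ell_H=s\}$, because $z_2$ is a cycle and the set $\{x\in V:\ell_H(x)\le s\}$ is closed in $M$.

The subset $\{\ell_P<\mu\}/H$ of $N=\H^4/H$ contains $U=\{\ell_H<2s\}$, and it covers $V$ with degree at most 6. Pull back $\omega$, $C_0m|_V$ and $Z_V$ to this cover. The support of the lifted form meets $T$ in a compact set. At a point $x\in V$ with $\ell_H(x)=s$ we have $\mu/24\le\ell(x)\le\mu/2$, so $B(x,\varepsilon)$ is an embedded ball contained in $V$. Hence (\ref{thick}) implies (\ref{dom}) for the lifted form and measure. Theorem \ref{tube} now gives
\begin{equation}\label{thin}
\Big|\int_{Z_V}\omega\Big|\lesssim|z_1|\,|\partial Z_V|\lesssim|z_1|\,|z_2\cap V| .
\end{equation}

3.5. Step 4. By compactness of $z_2$, only finitely many $Z_V$ are nonzero. The remaining chain $z_2-\sum_VZ_V$ has mass at most $|z_2|$ and lies in $\{\ell\ge\mu/24\}$. By (\ref{thick}), the integral of $\omega$ over it is at most $C_0|z_1||z_2|$ in absolute value. Adding the estimates (\ref{thin}) for the disjoint sets $V$, we obtain (\ref{goal}). Theorem \ref{main} is proved. \qed

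\section{Appendix}

4.1. Here we justify the claim made in 1.5. A \emph{point of intersection} of maps $\varphi_j:\Sigma_j\to M$ will mean a pair $(y_1,y_2)$ with $\varphi_1(y_1)=\varphi_2(y_2)$. For maps in general position these pairs correspond to the common points of the two images. (Some such convention is necessary: by collapsing an arc through the common points, one can always make the images meet in at most one point.)

\begin{prop}\label{example}
There is a complete oriented hyperbolic 4-manifold $M$ with the following property. For every $n\ge1$ there are incompressible maps $\sigma_1,\sigma_2$ of the closed surface of genus 2 to $M$ such that any maps homotopic to $\sigma_1,\sigma_2$ have at least $2n$ points of intersection.
\end{prop}

We spin two surfaces around a cusp of rank 3. In dimension 3 such spinning goes back to Thurston; see \cite{HRW} and the references there. The group is built by the usual Klein--Maskit combination argument.

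\medskip
4.2. {\bf The manifold.} Let $P$ be generated by the translations $\tau_i$ by $6e_i$ $(i=1,2,3)$ of the upper half-space. Consider the lines $L_1=\R e_1$ and $L_2=\R e_2+3e_3$. Let $\Pi_j$ be the vertical half-plane over $L_j$, and $W_j$ the closed Euclidean 1-neighborhood of $L_j$. Call the $P$-translates of $W_1$ and $W_2$ \emph{cylinders}. Distinct cylinders are disjoint, all of them miss the horoball $D=\{x_4>1\}$, and $W_j$ is the only one that meets $\Pi_j$.

The commutator subgroup of $PSL(2,\Z)$ uniformizes a once-punctured torus with cusp of width 6. Let $F_j$ be a copy of it acting on $\Pi_j$, with cusp group $\langle\tau_j\rangle$, and extended to $\H^4$. An element of $F_j\setminus\langle\tau_j\rangle$ is the inversion in a sphere of radius at most 1 centered on $L_j$, followed by the reflection in a hyperplane orthogonal to $L_j$. So it maps the complement of $W_j$ into $W_j$.

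The group $G=F_1*_{\langle\tau_1\rangle}P*_{\langle\tau_2\rangle}F_2$ is torsion-free. Each element of $G\setminus P$ is a reduced word
$$
w=p_0\gamma_1p_1\cdots\gamma_kp_k,\qquad k\ge1,\quad p_i\in P,\quad \gamma_i\in F_{j_i}\setminus\langle\tau_{j_i}\rangle,
$$
where reduced means that $p_iW_{j_{i+1}}\ne W_{j_i}$ for $0<i<k$. By induction, $w$ maps the complement of $p_k^{-1}W_{j_k}$ into $p_0W_{j_1}$. In particular $wD\cap D=\emptyset$. Hence $G$ acts faithfully and discretely, and $D/P$ embeds in $M=\H^4/G$.

If $k\ge1$ is minimal in the coset $wF_j$, then $p_k^{-1}W_{j_k}\ne W_j$, and so $w\Pi_j\subset p_0W_{j_1}$. Therefore the only $G$-translates of $\Pi_j$ which meet $D$ are its $P$-translates. If $k\ge1$ is minimal in $F_1wF_2$, then also $p_0W_{j_1}\ne W_1$, and so $w\Pi_2$ misses $\Pi_1$. The $P$-translates of $\Pi_2$ miss $\Pi_1$ as well. Thus $\Pi_1$ and $\Pi_2$ have disjoint images in $M$.

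\medskip
4.3. {\bf The surfaces.} Let $Y_j$ be the one-holed torus obtained by cutting off the cusp of $\Pi_j/F_j$ at the height $x_4=j+1$. The translations by $ve_3$, $0\le v\le6n$, sweep $\partial Y_j$ through a horizontal annulus, both ends of which map to $\partial Y_j$ in $M$. Two copies of $Y_j$ joined by this annulus define $\sigma_j$. On fundamental groups, $\sigma_j$ maps the two factors of $F_j*_{\langle\tau_j\rangle}F_j$ to $F_j$ and $\tau_3^nF_j\tau_3^{-n}$. Reduced words go to reduced words, so $\sigma_j$ is incompressible.

Let $\hat M$ be the infinite cyclic cover defined by the homomorphism $G\to\Z$ which kills $F_1,F_2$ and sends $\tau_3$ to 1. Each $\sigma_j$ lifts to a map $\hat\sigma_j$ into $\hat M$. By 4.2, the surfaces $\hat\sigma_1$ and $\tau_3^i\hat\sigma_2$ can meet only in $D/\langle\tau_1,\tau_2\rangle$. There, with $x_1,x_2$ taken modulo 6, they are given respectively by
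$$
x_2=0,\qquad (x_3,x_4)\in\big(\{0,6n\}\times(1,2]\big)\cup\big([0,6n]\times\{2\}\big),
$$
$$
x_1=0,\qquad (x_3-3-6i,\,x_4)\in\big(\{0,6n\}\times(1,3]\big)\cup\big([0,6n]\times\{3\}\big).
$$
For each $i$ with $-n\le i<n$ they meet in exactly one point, transversally. So their algebraic intersection number in $\hat M$ is $\pm1$.

Now let $\varphi_j$ be homotopic to $\sigma_j$, and lift the homotopies. For each of these $2n$ values of $i$ there must be a pair $(y_1,y_2)$ with $\hat\varphi_1(y_1)=\tau_3^i\hat\varphi_2(y_2)$. The pairs are distinct because the deck group acts freely. This proves Proposition \ref{example}. \qed

\begin{thebibliography}{HRW}

\bibitem[Be]{Be} I. Belegradek, {\em Intersections in hyperbolic manifolds}, Geom. Topol. 2 (1998), p. 117--144.

\bibitem[BP]{BP} R. Benedetti, C. Petronio, ``Lectures on Hyperbolic Geometry'', Universitext, Springer, 1992.

\bibitem[BSV]{BSV} N. Bergeron, M. H. \c{S}eng\"un, A. Venkatesh, {\em Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. 165 (2016), p. 1629--1693.

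\bibitem[BD]{BD} J. Brock, N. Dunfield, {\em Norms on the cohomology of hyperbolic 3-manifolds}, Invent. Math. 210 (2017), p. 531--558.

\bibitem[G]{G} M. Gromov, {\em Volume and bounded cohomology}, Publ. Math. IHES 56 (1982), p. 5--99.

\bibitem[GLT]{GLT} M. Gromov, H. B. Lawson, W. Thurston, {\em Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IHES 68 (1988), p. 27--45.

\bibitem[HRW]{HRW} X. H. Han, Z. Rao, J. Wan, {\em Counting surface subgroups in cusped hyperbolic 3-manifolds}, arXiv:2602.20098.

\bibitem[Ka]{Ka} M. Kapovich, {\em Intersection pairing on hyperbolic 4-manifolds}, MSRI preprint, 1992; arXiv:2510.16848.

\bibitem[MM]{MM} D. Massart, B. Muetzel, {\em On the intersection form of surfaces}, arXiv:1302.4692.

\bibitem[MQ]{MQ} V. Mathai, D. Quillen, {\em Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986), p. 85--110.

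\bibitem[R]{R} A. Reznikov, {\em Yamabe spectra}, Duke Math. J. 89 (1997), p. 87--94.

\bibitem[W]{W} J. Wolf, ``Spaces of Constant Curvature'', 6th edition, AMS Chelsea, 2011.

\end{thebibliography}
\end{document}
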